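\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\glue}{\mathbin{\triangleright}}

\title{Independent sets and longest paths in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1983, Laborde, Payan and Xuong conjectured that every digraph has an independent set which meets all of its longest directed paths. The conjecture would strengthen the Gallai--Roy theorem, and it is the first case of the Directed Path Partition Conjecture. It has been verified for several classes of digraphs.

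We disprove it in a strong form: for every $k\ge 1$ there is an oriented graph in which every set of vertices meeting all longest paths contains $k+1$ pairwise adjacent vertices. Consequently, the Directed Path Partition Conjecture fails for every fixed value of one of its two parameters. We also give an explicit counterexample on $8372$ vertices. The proof has two ingredients. One is a rigid digraph whose longest paths all start in a clique, although any few vertices of this clique can be avoided. The other is a gluing operation which adds many arcs between shifted copies of such digraphs without creating a longer path.
\end{abstract}

\maketitle

\section{Introduction}

One of the classical links between graph coloring and directed graphs is the theorem of Gallai~\cite{gallai} and Roy~\cite{roy}. It states that every digraph $D$ satisfies $\chi(D)\le\lambda(D)$, where $\chi(D)$ is the chromatic number of the underlying graph and $\lambda(D)$ is the largest number of vertices on a directed path. It is natural to try to prove this by induction: find an independent set whose deletion decreases $\lambda$, use it as a color class, and repeat. The theorem has short proofs by other means, but they do not supply such a set. Laborde, Payan and Xuong conjectured that it always exists. Let us call a set of vertices a \emph{transversal} of $D$ if it meets every longest directed path.

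\begin{conjecture}[Laborde, Payan and Xuong~\cite{lpx}]\label{conj:lpx}
Every digraph has an independent transversal.
\end{conjecture}

The conjecture holds for every digraph with a \emph{kernel}, that is, an independent set containing an out-neighbor of every other vertex, because a path which avoids a kernel can be extended. This covers acyclic and symmetric digraphs. Further sufficient conditions were found by Galeana-S\'anchez and Rinc\'on-Mej\'{\i}a~\cite{gr}. Havet~\cite{havet} proved the conjecture for digraphs of independence number at most two. Various generalizations of tournaments were treated by Bang-Jensen, Nielsen and Yeo~\cite{bny} and by Galeana-S\'anchez and G\'omez~\cite{gg}. To our knowledge, the general case has remained open. The same goes for a stronger version (cf.~\cite{lpx,havet}), which asks in addition that every vertex of the transversal be the first vertex of a longest path.

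A set $A$ is independent precisely when $\lambda(D[A])\le 1$. Thus Conjecture~\ref{conj:lpx} is the case $a=1$ of the following statement, which is known as the Directed Path Partition Conjecture.

\begin{conjecture}[cf.~\cite{dppc,bny}]\label{conj:dppc}
Let $D$ be a digraph and let $a,b\ge 1$ be integers with $a+b=\lambda(D)$. Then $V(D)$ has a partition into sets $A$ and $B$ with $\lambda(D[A])\le a$ and $\lambda(D[B])\le b$.
\end{conjecture}

\medskip
\paragraph*{\textbf{Our results.}}
We disprove both conjectures. In fact, we show that one cannot even guarantee a transversal of bounded chromatic number, or of bounded clique number.

\begin{theorem}\label{thm:main}
For every $k\ge 1$ there is an oriented graph in which every transversal contains a clique of size $k+1$.
\end{theorem}

The case $k=1$ refutes Conjecture~\ref{conj:lpx}. Moreover, Conjecture~\ref{conj:dppc} fails for \emph{every} value of $a$. To see this, let $D$ be given by Theorem~\ref{thm:main} with $k=a$. Since tournaments have Hamiltonian paths, we have $b:=\lambda(D)-a\ge1$, and no set $A$ with $\lambda(D[A])\le a$ is a transversal. So deleting such a set does not decrease $\lambda$ at all, whereas Conjecture~\ref{conj:dppc} asks for a decrease by $a$.

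We derive Theorem~\ref{thm:main} from the following more specific result. It gives digraphs in which no small set of vertices meets all longest paths near their beginning.

\begin{theorem}\label{thm:gadget}
For all integers $k,w\ge 1$ there are an oriented graph $H$ and a clique $K$ of $H$ such that $\mu:=\lambda(H)>w$ and the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} Every path of $H$ whose first vertex is not in $K$ has at most $\mu-w$ vertices.
\item\label{G2} For every $U\subseteq K$ with $|U|\le k$, there is a path with $\mu$ vertices in $H-U$.
\end{enumerate}
For $k=w=1$ one can take $|V(H)|=47$ and $\mu=46$.
\end{theorem}

We call such a pair $(H,K)$ a \emph{$(k,w)$-gadget}. A $(1,1)$-gadget already refutes the stronger version of Conjecture~\ref{conj:lpx} mentioned above: its longest paths all start in $K$, and no independent subset of $K$ is a transversal.

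The digraphs produced by our proof of Theorem~\ref{thm:main} are very large. For Conjecture~\ref{conj:lpx} itself there is a more economical argument, which gives the following. We have not tried to minimize the number of vertices.

\begin{theorem}\label{thm:explicit}
There is an oriented graph on $8372$ vertices, with longest paths on $91$ vertices, that has no independent transversal.
\end{theorem}

Our strategy has a parallel in the work of Skottova and Steiner~\cite{ss} on a problem of Erd\H{o}s about vertex-critical graphs, which in turn builds on a construction of Jensen~\cite{jensen}. They fix a periodic coloring that certifies the colorability of all vertex-deleted subgraphs, and then add a large number of edges that are compatible with this certificate. The new edges force the local structure of any hypothetical coloring to propagate along the whole graph, until it produces a conflict at the far end. We use a different certificate, namely an assignment of time intervals to the vertices which bounds the length of all paths. We add arcs that are compatible with it, and these force a hypothetical independent transversal to use later and later vertices, until no time is left. No result of~\cite{ss,jensen} is needed. Apart from a classical theorem of Erd\H{o}s on tournaments (Lemma~\ref{lem:erdos}), which is not required for Theorem~\ref{thm:explicit}, the proofs are self-contained.

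\medskip
\paragraph*{\textbf{Notation.}}
Digraphs are finite and have no loops or parallel arcs. We write $u\to v$ for an arc from $u$ to $v$. An \emph{oriented graph} is a digraph without directed cycles of length two. Two vertices are \emph{adjacent} if there is an arc between them in some direction, and \emph{cliques} and \emph{independent sets} are defined with respect to this adjacency. All paths are directed. The \emph{order} $|P|$ of a path $P$ is its number of vertices. The \emph{converse} of a digraph is obtained by reversing all arcs. We write $D[X]$ for the subdigraph induced by $X$, and $[a,b]$ for the set of integers $t$ with $a\le t\le b$.

\medskip
\paragraph*{\textbf{Organization.}}
In Section~\ref{sec:deduce} we introduce the gluing operation and use it to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:gadget}. Section~\ref{sec:explicit} contains the explicit counterexample. The gadgets of Theorem~\ref{thm:gadget} are constructed in Section~\ref{sec:gadget}, which is independent of the two preceding sections. We close with open problems in Section~\ref{sec:conc}.

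\section{Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:gadget}}\label{sec:deduce}

We begin with the certificate that will control the length of paths. It helps to think of a path as visiting one vertex per unit of time.

\begin{definition}
An \emph{$L$-schedule} of a digraph $Q$ assigns to every vertex $v$ a non-empty interval $I(v)=[\ell(v),r(v)]\subseteq[1,L]$ in such a way that every path $P$, with first vertex $u$ and last vertex $v$, satisfies
\[
|P|\le r(v)-\ell(u)+1 .
\]
An \emph{$L$-scheduled graph} is an oriented graph together with an $L$-schedule.
\end{definition}

Every $L$-scheduled graph $Q$ satisfies $\lambda(Q)\le L$. Given $L$-scheduled graphs $Q_1,\dots,Q_m$, we define
\[
Q_1\glue Q_2\glue\cdots\glue Q_m
\]
as follows. Take their disjoint union, keep all intervals, and add the arc $u\to v$ whenever
\[
u\in V(Q_i),\qquad v\in V(Q_j),\qquad i<j\qquad\text{and}\qquad r(u)<\ell(v).
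\]

\begin{lemma}[Gluing]\label{lem:glue}
If $Q_1,\dots,Q_m$ are $L$-scheduled graphs, then so is $Q_1\glue\cdots\glue Q_m$.
\end{lemma}

\begin{proof}
Every new arc leads from some $Q_i$ to some $Q_j$ with $i<j$, so the result is an oriented graph. Let $P$ be a path in it. Deleting the new arcs splits $P$ into consecutive subpaths $P_1,\dots,P_s$, each of which lies in one of $Q_1,\dots,Q_m$. Let $x_t$ and $y_t$ be the first and the last vertex of $P_t$. For $t<s$ the arc $y_t\to x_{t+1}$ is new, and hence
\[
|P_t|\le r(y_t)-\ell(x_t)+1\le \ell(x_{t+1})-\ell(x_t).
\]
Adding these inequalities to $|P_s|\le r(y_s)-\ell(x_s)+1$ gives $|P|\le r(y_s)-\ell(x_1)+1$.
\end{proof}

We next describe three kinds of scheduled graphs, which we call \emph{blocks}. Each block \emph{occupies} a subinterval of $[1,L]$. Let $(H,K)$ be a $(k,w)$-gadget, let $\mu=\lambda(H)$, and let $[a,b]\subseteq[1,L]$ be an interval with $\mu$ elements.
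\begin{itemize}
\item The \emph{forward block} occupying $[a,b]$ is a copy of $H$, with $I(v)=[a,b]$ for $v\in K$ and $I(v)=[a+w,b]$ for $v\notin K$.
\item The \emph{backward block} occupying $[a,b]$ is a copy of the converse of $H$, with $I(v)=[a,b]$ for $v\in K$ and $I(v)=[a,b-w]$ for $v\notin K$.
\item For $t\in[1,L]$, the \emph{trivial block} occupying $\{t\}$ is a single vertex $v$ with $I(v)=\{t\}$.
\end{itemize}
These assignments are $L$-schedules. Indeed, the intervals are non-empty because $\mu>w$. In a forward block, the definition requires that paths starting in $K$ have order at most $\mu$ and that all other paths have order at most $\mu-w$. This holds by $\lambda(H)=\mu$ and~\ref{G1}. In a backward block the same applies with last vertices in place of first vertices. We call the copy of $K$ in a forward or backward block its \emph{core}. The core of a trivial block is empty.

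A \emph{$k$-chain} is an $L$-scheduled graph $B_1\glue\cdots\glue B_m$, where $B_1,\dots,B_m$ are blocks whose occupied intervals partition $[1,L]$ from left to right, and all non-trivial blocks come from a $(k,w)$-gadget for some $w$. Note that a chain contains all arcs from $B_i$ to $B_j$ for $i<j$. We say that a chain is \emph{blind} on a set $T\subseteq[1,L]$ if $I(v)\cap T=\emptyset$ for every vertex $v$ outside the cores.

\begin{lemma}\label{lem:chain}
Let $Q$ be a $k$-chain which is blind on $T$. Then $\lambda(Q)=L$, and every transversal of $Q$ without a clique of size $k+1$ contains a vertex $x$ with $I(x)\cap T=\emptyset$.
\end{lemma}

\begin{proof}
Let $X$ be a subset of the union of the cores that has no clique of size $k+1$. Then $X$ has at most $k$ vertices in each core. By~\ref{G2}, every block contains a path avoiding $X$ whose order is the size of the occupied interval. The concatenation of these paths is a path of order $L$ in $Q-X$. Taking $X=\emptyset$ and using Lemma~\ref{lem:glue}, we see that $\lambda(Q)=L$. It also follows that no such set $X$ is a transversal. So every transversal without a clique of size $k+1$ contains a vertex outside the cores, and this vertex is as required.
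\end{proof}

A single forward or backward block makes a chain blind on $w$ consecutive times. To handle an arbitrary set of $k$ times, we choose $w$ so that any two of them are either close enough to share a block or far enough apart to lie in different blocks.

\begin{lemma}\label{lem:blind}
For every $k\ge1$ there is an integer $L$ such that for every $T\subseteq[1,L]$ with $|T|\le k$, some $L$-scheduled $k$-chain is blind on $T$.
\end{lemma}

\begin{proof}[Proof, assuming Theorem~\ref{thm:gadget}]
For every $w\ge 1$ fix a $(k,w)$-gadget, and let $\mu(w)>w$ be the order of its longest paths. Define $g_0<g_1<\dots<g_k$ by
\[
g_0:=1,\qquad g_i:=2\mu(kg_{i-1})\quad\text{for } i\in[1,k],
\]
and let $L:=g_k$.

Let $T\subseteq[1,L]$ with $|T|\le k$ be given. There are at most $k-1$ differences between consecutive elements of $T$, so for some $i\in[1,k]$ none of them lies in $[g_{i-1}+1,g_i]$. Put $w:=kg_{i-1}$ and $\mu:=\mu(w)$, so that $g_i=2\mu\le L$. Split $T$ into \emph{clusters} by cutting at every difference larger than $g_{i-1}$. Then elements of distinct clusters differ by more than $2\mu$, while every cluster $C$ satisfies
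\[
\max C-\min C\le (k-1)g_{i-1}\le w-1 .
\]

For every cluster $C$ we choose one block, made from our $(k,w)$-gadget. If $\min C+\mu-1\le L$, we take the forward block occupying $[\min C,\min C+\mu-1]$. The cluster $C$ then lies among the first $w$ elements of this interval. Otherwise $\max C>L-\mu+1>\mu$, and we take the backward block occupying $[\max C-\mu+1,\max C]$. Now $C$ lies among the last $w$ elements of the interval. In both cases $I(v)\cap C=\emptyset$ for all vertices $v$ of the block outside its core.

The interval occupied by the block of $C$ contains $C$ and has $\mu$ elements. Hence the intervals chosen for distinct clusters are disjoint, and each of them meets $T$ only in its own cluster. Filling the rest of $[1,L]$ with trivial blocks gives a $k$-chain which is blind on $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:gadget}]
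Let $L$ be as in Lemma~\ref{lem:blind}. For every $T\subseteq[1,L]$ with $|T|\le k$ let $Q_T$ be a $k$-chain which is blind on $T$, and let $R$ be the disjoint union of all the $Q_T$. This is an $L$-scheduled graph. Put $N:=kL^{2k+2}+1$ and
\[
D:=R_1\glue R_2\glue\cdots\glue R_N,
\]
where $R_1,\dots,R_N$ are copies of $R$. By Lemmas~\ref{lem:glue} and~\ref{lem:chain}, $D$ is an oriented graph with $\lambda(D)=L$, and the longest paths of each copy of each $Q_T$ are longest paths of $D$.

Suppose that $X$ is a transversal of $D$ without a clique of size $k+1$. Then $X$ restricts to a transversal of every copy of every $Q_T$. Fix $n\in[1,N]$ and consider the family $\mathcal I_n:=\{I(x): x\in X\cap V(R_n)\}$. By Lemma~\ref{lem:chain}, every $T\subseteq[1,L]$ with $|T|\le k$ is disjoint from some member of $\mathcal I_n$.

It follows that $\mathcal I_n$ contains $k+1$ pairwise disjoint intervals. Indeed, select an interval with the smallest right endpoint, discard all intervals containing this endpoint, and repeat until no interval is left. The selected intervals are pairwise disjoint. The set of their right endpoints meets every member of $\mathcal I_n$, so more than $k$ intervals are selected.

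There are at most $L^{2k+2}$ sequences of $k+1$ subintervals of $[1,L]$. By the choice of $N$, there are therefore indices $n_0<n_1<\dots<n_k$ and pairwise disjoint intervals $I_0,I_1,\dots,I_k$, listed from left to right, which all belong to each of $\mathcal I_{n_0},\dots,\mathcal I_{n_k}$. For $i\in[0,k]$ pick $x_i\in X\cap V(R_{n_i})$ with $I(x_i)=I_i$. If $i<j$, then $n_i<n_j$ and $r(x_i)<\ell(x_j)$, so $x_i\to x_j$ is an arc of $D$. Thus $\{x_0,\dots,x_k\}\subseteq X$ is a clique of size $k+1$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:explicit}}\label{sec:explicit}

For $k=1$ a single chain for each time suffices, provided that the chains are glued in the right order. The propagation described in the introduction is most visible in this case.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}, assuming Theorem~\ref{thm:gadget}]
We use the $(1,1)$-gadget with $47$ vertices and $\mu=46$, and we put $L:=91$. For $t\in[1,91]$ let $Q_t$ be the $1$-chain whose only non-trivial block is
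\begin{itemize}
\item the forward block occupying $[t,t+45]$, if $t\le 46$, and
\item the backward block occupying $[t-45,t]$, if $t\ge 47$.
\end{itemize}
Then $Q_t$ is blind on $\{t\}$ and has $47+45=92$ vertices. Let
\[
D:=Q_{91}\glue Q_{90}\glue\cdots\glue Q_1 .
\]
By Lemmas~\ref{lem:glue} and~\ref{lem:chain}, this is an oriented graph on $91\cdot 92=8372$ vertices with $\lambda(D)=91$.

Suppose that $X$ is an independent transversal of $D$. By Lemma~\ref{lem:chain}, for every $t\in[1,91]$ there is a vertex $x_t\in X\cap V(Q_t)$ with $t\notin I(x_t)$. We show by induction that $\ell(x_t)>t$. For $t=1$ this follows from $1\notin I(x_1)$. Assume that it holds for some $t<91$. Since $X$ is independent, $x_{t+1}\to x_t$ is not an arc of $D$, and so
\[
r(x_{t+1})\ge \ell(x_t)\ge t+1 .
\]
As $t+1\notin I(x_{t+1})$, this gives $\ell(x_{t+1})>t+1$. In the end we obtain $\ell(x_{91})>91$, which is impossible because $I(x_{91})$ is a non-empty subset of $[1,91]$.
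\end{proof}

\section{Proof of Theorem~\ref{thm:gadget}}\label{sec:gadget}

Fix $k,w\ge1$. The clique of our gadget is supplied by the following theorem, which answered a question of Sch\"utte.

\begin{lemma}[Erd\H{o}s~\cite{erdos}]\label{lem:erdos}
For every $m\ge 1$ there is a tournament with more than $m$ vertices in which every set of at most $m$ vertices has a common in-neighbor.
\end{lemma}

Take such a tournament for $m=k+w-1$, and let $K$ be its vertex set. If $k=w=1$, we take the directed triangle. Put $p:=|K|-k-w\ge0$, and let $U_1,\dots,U_J$ be the $k$-element subsets of $K$.

For each $j\in[1,J]$ choose vertices $s_1,\dots,s_w$ one after another, letting $s_t$ be a common in-neighbor of $U_j\cup\{s_1,\dots,s_{t-1}\}$. Put $S_j:=\{s_1,\dots,s_w\}$ and $v_{j,0}:=s_1$. Then $S_j$ is a set of $w$ vertices disjoint from $U_j$, it is spanned by a path ending in $v_{j,0}$, and
\begin{equation}\label{eq:noarc}
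\text{there is no arc from $U_j$ to $S_j$.}
\end{equation}
Enumerate the vertices of $K\setminus(U_j\cup S_j)$ as $v_{j,1},\dots,v_{j,p}$.

We first define an auxiliary digraph $H_0$. Its vertex set is $K\cup W$, where $W$ consists of new vertices
\[
u_0,u_1,\dots,u_J\qquad\text{and}\qquad a_{j,i},\ b_{j,i},\ c_{j,i}\quad\text{for } j\in[1,J],\ i\in[0,p].
\]
With the convention $v_{j,p+1}:=u_0$, the arcs of $H_0$ are the following, for all $j\in[1,J]$ and $i\in[0,p]$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The arcs of the tournament on $K$.
\item\label{A2} The arcs of the two paths $a_{j,i}\to b_{j,i}\to c_{j,i}$ and $c_{j,i}\to b_{j,i}\to a_{j,i}$.
\item\label{A3} The arcs $v_{j,i}\to a_{j,i}$ and $c_{j,i}\to v_{j,i+1}$.
\item\label{A4} The arcs $u_{j-1}\to u_j$, \ $u_{j-1}\to c_{j,0}$ and $a_{j,p}\to u_j$, and the arc $a_{j,i}\to c_{j,i+1}$ if $i<p$.
\end{enumerate}
We call $\{a_{j,i},b_{j,i},c_{j,i}\}$ a \emph{switch} of \emph{group} $j$. The \emph{spine} is the path with vertex set $W$ which visits $u_0,u_1,\dots,u_J$ in this order and whose part from $u_{j-1}$ to $u_j$ is
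\[
u_{j-1},\ c_{j,0},b_{j,0},a_{j,0},\ \dots,\ c_{j,p},b_{j,p},a_{j,p},\ u_j .
\]
Every arc of type~\ref{A4} is either an arc of the spine or a shortcut $u_{j-1}\to u_j$, which bypasses exactly the switches of group $j$. The vertex $u_J$ has no out-neighbor. Paths that can be traversed in either of two directions are a standard device in hardness proofs for the directed Hamiltonian path problem (see for instance~\cite{sipser}), and our switches are borrowed from there.

The next two lemmas contain what we need to know about $H_0$.

\begin{lemma}[Existence]\label{lem:exist}
For every $j\in[1,J]$ there is a path in $H_0$ with vertex set $V(H_0)\setminus U_j$.
\end{lemma}

\begin{proof}
Start with a path that spans $S_j$ and ends in $v_{j,0}$. Continue along
\begin{equation}\label{eq:route}
a_{j,0},b_{j,0},c_{j,0},\ v_{j,1},\ a_{j,1},b_{j,1},c_{j,1},\ \dots,\ v_{j,p},\ a_{j,p},b_{j,p},c_{j,p},\ u_0 .
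\end{equation}
Then follow the spine to $u_J$, using the shortcut $u_{j-1}\to u_j$ to bypass group $j$.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $P$ be a path in $H_0$ with $W\subseteq V(P)$. Then $|V(P)\cap K|\le p+w$. If the first vertex of $P$ is not in $K$, then $|V(P)\cap K|\le p$.
\end{lemma}

Before proving Lemma~\ref{lem:rigid}, we deduce Theorem~\ref{thm:gadget}. For this we only have to make it expensive to miss a vertex of $W$.

\begin{proof}[Proof of Theorem~\ref{thm:gadget}, assuming Lemma~\ref{lem:rigid}]
Let $M:=k+w\ge2$. Construct $H$ from $H_0$ by replacing every $x\in W$ with a path $E_x$ of order $M$. Arcs that entered $x$ now enter the first vertex of $E_x$, and arcs that left $x$ now leave the last vertex of $E_x$. Every directed cycle of length two in $H_0$ meets $W$ and is lengthened by this operation. So $H$ is an oriented graph, and $K$ is a clique in it. Put
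\[
\mu:=M|W|+p+w>w.
\]
Every $U\subseteq K$ with $|U|\le k$ is contained in some $U_j$, so by Lemma~\ref{lem:exist} there is a path of order $\mu$ in $H-U$.

Now let $P$ be any path in $H$. If $P$ is disjoint from some $E_x$, then, since $|K|=p+M$,
\[
|P|\le M(|W|-1)+|K|=\mu-w .
\]
So assume that $P$ meets every $E_x$. No arc leaves $E_{u_J}$, so $P$ ends in $E_{u_J}$ and does not start there. As $E_x$ has only one vertex with in-neighbors outside $E_x$ and only one vertex with out-neighbors outside $E_x$, a path can leave $E_x$ and return to it only if it both starts and ends in $E_x$. Hence contracting every $E_x$ turns $P$ into a path $P_0$ of $H_0$ with $W\subseteq V(P_0)$. It satisfies $|P|\le M|W|+|V(P_0)\cap K|$, and it starts in $K$ if and only if $P$ does. By Lemma~\ref{lem:rigid} we have $|P|\le\mu$, and $|P|\le\mu-w$ if $P$ starts outside $K$.

This proves $\lambda(H)=\mu$, as well as~\ref{G1} and~\ref{G2}. For $k=w=1$ we have $|K|=J=3$, $p=1$, $M=2$ and $|W|=4+18=22$. Thus $|V(H)|=47$ and $\mu=46$.
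\end{proof}

\medskip
\paragraph*{\textbf{Motivation and overview of the proof.}}
It remains to prove Lemma~\ref{lem:rigid}. A path containing all of $W$ has to visit the middle vertex of every switch. Unless it starts at this vertex, it must cross the switch from one end to the other, and so it cannot use the switch to change between arcs of types~\ref{A3} and~\ref{A4}. As a result, once the path follows the spine, it is trapped there (Claim~\ref{cl:trap}). This lets us rule out a start in the middle of a switch (Claim~\ref{cl:noexc}). We then show that the part of the path along the spine covers all groups except at most one (Claim~\ref{cl:groups}). The remaining group dictates how the path visits $K$.

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Since $u_J$ has no out-neighbor, it is the last vertex of $P$. In particular, every other vertex of $W$ has a successor on $P$.

When considering a single switch we omit the indices and write $a,b,c$ for its vertices. We call the switch \emph{positive} if $a\to b\to c$ is a subpath of $P$, \emph{negative} if $c\to b\to a$ is a subpath of $P$, and \emph{exceptional} if $b$ is the first vertex of $P$. The only neighbors of $b$ are $a$ and $c$, so every switch is of exactly one of these three kinds. At most one switch is exceptional. Apart from the arcs inside the switch,
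\begin{itemize}
\item $a$ has one incoming arc, of type~\ref{A3}, and one outgoing arc, of type~\ref{A4};
\item $c$ has one incoming arc, of type~\ref{A4}, and one outgoing arc, of type~\ref{A3}.
\end{itemize}
Moreover, all arcs leaving $u_0,\dots,u_{J-1}$ have type~\ref{A4}. The arcs entering $u_0$ are the arcs $c_{j,p}\to u_0$, which have type~\ref{A3}.

\begin{claim}\label{cl:trap}
Once $P$ has used an arc of type~\ref{A4}, it uses only arcs of type~\ref{A4} and arcs inside negative switches, until it ends or enters the vertex $c$ of an exceptional switch by an arc of type~\ref{A4}. During this time it moves forward in the order of the spine.
\end{claim}

\begin{proof}
An arc of type~\ref{A4} enters either some $u_j$ or the vertex $c$ of a switch. In the first case, $P$ ends or continues with an arc of type~\ref{A4}. In the second case, $c$ is not preceded by $b$, so the switch is not positive. If it is not exceptional, then $P$ continues with $c\to b\to a$ and leaves $a$ by an arc of type~\ref{A4}. All of these arcs point forward along the spine, and the claim follows by repeating the argument.
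\end{proof}

\begin{claim}\label{cl:noexc}
No switch is exceptional.
\end{claim}

\begin{proof}
Suppose that $P$ starts at the vertex $b$ of a switch $\{a,b,c\}$.

\smallskip
\noindent\textbf{Case 1.} \emph{The second vertex of $P$ is $a$.} Then $P$ leaves $a$ by an arc of type~\ref{A4}. By Claim~\ref{cl:trap}, it moves forward along the spine until it ends or arrives at $c$. But $c$ precedes $a$ on the spine. So $P$ never visits $c$, which contradicts $W\subseteq V(P)$.

\smallskip
\noindent\textbf{Case 2.} \emph{The second vertex of $P$ is $c$.} Then $P$ does not enter $c$ by an arc of type~\ref{A4}. By Claim~\ref{cl:trap}, no arc of type~\ref{A3} comes after an arc of type~\ref{A4} on $P$. However, $a$ is not next to $b$ on $P$, so each of the two vertices $a$ and $u_0$ is entered by an arc of type~\ref{A3} and left by an arc of type~\ref{A4}. Whichever of them comes first on $P$, we obtain a contradiction.
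\end{proof}

Let $P'$ be the initial subpath of $P$ ending in $u_0$, and let $P''$ be the subpath from $u_0$ to $u_J$.

\begin{claim}\label{cl:groups}
The path $P''$ consists of $u_0,\dots,u_J$ and the negative switches. In each group, either all switches are positive or all are negative, and at most one group is positive.
\end{claim}

\begin{proof}
By Claims~\ref{cl:trap} and~\ref{cl:noexc}, after its first arc of type~\ref{A4} the path $P$ moves forward along the spine until it ends. As $u_0$ is the first vertex of the spine, $P'$ has no arc of type~\ref{A4}. Every negative switch is left by such an arc, and so lies on $P''$.

The first arc of $P''$ has type~\ref{A4}. Hence $P''$ uses only arcs of this type and arcs inside negative switches, and so it is obtained from the spine by taking some of the shortcuts. Thus for each group, $P''$ either contains all of its switches, which are then negative, or none of them, in which case they are all positive.

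Finally, if group $j$ is positive, then the successor of $c_{j,p}$ on $P$ is $u_0$. This can happen for at most one $j$.
\end{proof}

We can now finish the proof. If no group is positive, then all in-neighbors of $u_0$ lie on $P''$. So $P=P''$ and $V(P)\cap K=\emptyset$, and we are done.

Otherwise, let $j$ be the positive group. All of its switches lie on $P'$. For every $i\in[0,p]$, the successor of $c_{j,i}$ on $P$ is $v_{j,i+1}$, and $a_{j,i}$ is either preceded by $v_{j,i}$ or is the first vertex of $P$. If $P$ started at $a_{j,i}$ for some $i\ge1$, then $P'$ would be the part of the path~\eqref{eq:route} from $a_{j,i}$ to $u_0$. It would then miss $a_{j,0}$, which is impossible. Hence $P'$ ends with the whole of the path~\eqref{eq:route}.

Let $F$ be the (possibly empty) part of $P$ before $a_{j,0}$. Every vertex of $W$, and each of $v_{j,1},\dots,v_{j,p}$, lies on~\eqref{eq:route} or on $P''$. Therefore
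\[
V(F)\subseteq S_j\cup U_j\qquad\text{and}\qquad |V(P)\cap K|=p+|F| .
\]
If $P$ does not start in $K$, then $F$ is empty and $|V(P)\cap K|=p$. If $F$ is not empty, then it ends in $v_{j,0}\in S_j$. By~\eqref{eq:noarc} it contains no vertex of $U_j$, and so $|F|\le|S_j|=w$. This proves both assertions of the lemma.
\end{proof}

\section{Conclusive remarks}\label{sec:conc}

Our counterexamples are not strongly connected, and this is inherent in the method. If $r(u)<\ell(v)$ for two vertices of a scheduled graph, then by the definition of a schedule there is no path from $v$ to $u$. So in a strongly connected scheduled graph any two intervals intersect, whereas our arguments rely on disjoint intervals. The following special case of Conjecture~\ref{conj:lpx} is therefore not settled here.

\begin{problem}
Does every strongly connected digraph have an independent transversal?
\end{problem}

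By Havet's theorem~\cite{havet}, every counterexample to Conjecture~\ref{conj:lpx} has independence number at least three. Our examples have much larger independent sets, and we do not know how far his theorem extends.

\begin{problem}
What is the smallest independence number of a digraph without an independent transversal?
\end{problem}

Finally, Lemma~\ref{lem:glue} depends on the fact that the added arcs can be used in one direction only. Our results thus have no bearing on the Path Partition Conjecture for undirected graphs, that is, on Conjecture~\ref{conj:dppc} for symmetric digraphs.

\end{document}
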